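# Jamison's conjecture on slope-critical configurations holds for all large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Ungar's theorem, $n$ noncollinear points in the real plane determine at least $n-1$ directions. We classify the cases of equality for all sufficiently large $n$: they are exactly the four families described by Jamison and Hill. No symmetry or general position is assumed.

## 1. Introduction

Answering a question of Scott [S], Ungar [U] proved that $n$ noncollinear points in $\mathbb R^2$ determine at least $2\lfloor n/2\rfloor$ directions. A noncollinear set with exactly $n-1$ directions is called *critical*; its size is necessarily odd. Four infinite families of critical sets are known [JH, J1]. They consist of the affine images of the following sets.

* **Centred polygons:** the vertices and centre of a regular $2k$-gon, $k\ge2$.
* **Bipencils:** $\{(\pm1,0)\}\cup(\{0\}\times Y)$, where $0\in Y=-Y$ and $|Y|\ge3$.
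* **Exponential crosses:** $\{(0,0),(\pm\lambda^i,0),(0,\pm\lambda^j):0\le i\le s,\ 0\le j\le s'\}$, where $\lambda>1$.
* **Tricolumnar arrays:** the points $(\pm1,k-r/2)$ for $0\le k\le r$, $(0,\pm i)$ for $0\le i\le s$, and $(0,\pm(j-\frac12))$ for $1\le j\le s'$, where $r\ge1$ and $s,s'\ge0$.

Call a critical set *exceptional* if it belongs to none of these families. Jamison and Hill [JH] found 102 exceptional sets. Jamison conjectured that there are none with $n\ge50$ (see [J1, J3, FH]).

**Previous results.** Jamison classified the critical sets contained in two lines or in three parallel lines [J1]. For sets with no three points collinear, those with $n$ directions were classified by Jamison [J4], and those with $n+1$ directions ($n\ge7$) by Pilatte [P]. Elekes [E] obtained approximate structure for sets with $O(n)$ directions and many collinear points.

The most recent progress on the conjecture that I know of is due to Fernández-Merchant and Hämäläinen [FH]. They assume that the set is centrally symmetric and also in *noncentral general position*, meaning that only halving lines may contain more than two points. They show that the only exceptional set with both properties is one configuration of 13 points.

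**New results.** Our main theorem removes both hypotheses.

**Theorem A.** *There is an absolute constant $n_0$ such that every critical set of $n\ge n_0$ points is a centred polygon, a bipencil, an exponential cross or a tricolumnar array.*

In particular, every large critical set is centrally symmetric. Adding the centre to a centrally symmetric set creates no new direction. So Theorem A also classifies the large centrally symmetric sets with $n$ even and $n$ directions: they are the four families with the centre removed. This too was proved in [FH] only in noncentral general position.

One hypothesis of [FH] can be dropped for every $n$.

**Theorem B.** *Every critical set in noncentral general position is centrally symmetric.*

We do not obtain the conjectured value $n_0=50$. Our constant is very large and is not computed.

**Method.** We use the allowable sequences of Goodman and Pollack [GP]. Ungar's argument counts crossings of the middle of a permutation. We observe that for a critical set it is also tight, up to a bounded error, at every position near the middle. This produces a tiling by squares. Geometry forces the squares to be small and the tiling to be periodic. An exceptional set is therefore a union of boundedly many arithmetic progressions, which leads to a contradiction.

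The centre and spokes of Section 2 go back to Jamison [J2]; we reprove what we need. Section 4 is in the spirit of [E], and the passage from near-equality to a bounded number of structured pieces is in the spirit of Green and Tao [GT]. The one outside tool is Jarník's theorem [Ja]: a strictly convex arc of length $L\ge1$ contains $O(L^{2/3})$ integer points. We use it in the following form.

**(J)** Let $\lambda>0$, $\lambda\ne1$ and $\alpha\beta\neq0$. Each of the equations $\alpha\lambda^i+\beta\lambda^j=1$ and $\alpha i+\beta\lambda^j=\gamma$ has $O(L^{2/3})$ integer solutions with $i$ and $j$ in given intervals of length $L$.

Implied constants are absolute unless a subscript indicates otherwise.

## 2. Ungar's argument at every barrier

Let $P$ be critical and put $N=n-1$. List its oriented directions counterclockwise as $\theta_T$, $T\in\mathbb Z$, so that $\theta_{T+N}=\theta_T+\pi$. Interpolate linearly to real *times* $\tau$. The *height* of $p$ at time $\tau$ is $\det((\cos\theta_\tau,\sin\theta_\tau),p)$.

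At noninteger times the heights are distinct, and we rank the points by *levels* $-N/2,\dots,N/2$. Adding $N$ to the time negates all levels.

A *block* at time $T\in\mathbb Z$ is the set of points of $P$ on a line of direction $\theta_T$, provided there are at least two. It occupies consecutive levels, and its order is reversed at time $T$. Two points share a block at exactly one time modulo $N$.

If a block at time $T$ has $k$ points and its levels are centred at $y_0$, its *diamond* is the region
$$|\tau-T|+|y-y_0|\le k/2$$
of the time–level plane. A *barrier* is a horizontal line halfway between consecutive levels. Suppose a block has levels on both sides of a barrier, with $d$ on the smaller side. Then it carries $d$ points upward across the barrier, and its diamond meets the barrier in the interval $[T-d,T+d]$. We call this interval its *trace*.

**Lemma 1** (essentially Ungar). *The traces on a barrier have disjoint interiors.*

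*Proof.* Suppose $[T-d,T+d]$ and $[T'-d',T'+d']$ overlap. Simultaneous blocks are disjoint, so we may assume $T<T'<T+d+d'\le T+N$.

Strictly between times $T$ and $T+N$, no block contains two points of the first block. So in a string of consecutive levels held by those points, only the two ends can change at the next integer time. Starting from the $2d$ levels nearest the barrier, we see that the two levels adjacent to the barrier hold points of the first block throughout $(T,T+d)$. Likewise they hold points of the second block throughout $(T'-d',T')$. Thus two points share blocks at both $T$ and $T'$, which is impossible. ∎

**Lemma 2.** *Some point $O\in P$ is always at level $0$. In a period of length $2N$, the traces cover each of the barriers $\pm(k+\frac12)$, $k\geq 0$, except for length at most $4k$.*

*Proof.* If a barrier has $F$ upward crossings per period, its traces have total length $2F$. Hence $F\le N$. A point that never crosses the barrier $\pm(k+\frac12)$ always has level in $[-k,k]$, so there are at most $2k+1$ such points. Therefore $F\ge N-2k$, which gives the second claim. Since $F<n$, some point never crosses the barrier $\frac12$, and this point is $O$. ∎

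Take $O$ as the origin. A *spoke* is the set of points of $P$ on an open ray from $O$, if this set is nonempty. Blocks containing $O$ are centred at level $0$, so opposite spokes have equal size.

List the spokes counterclockwise as $R_i$, $i\in\mathbb Z$, with $R_{i+t}$ opposite to $R_i$; here $t\ge2$. Let $R_i$ have $d_i$ points and direction $\theta_{T_i}$. Lemma 2 with $k=0$ gives
$$T_{i+1}-T_i=d_i+d_{i+1}.\tag{1}$$
Number the points of each spoke outward from $O$. If $p$ is the $j$th point of a spoke, let $p^*$ be the $j$th point of the opposite spoke.

**Lemma 3.**

1. *If $p$ is the $j$th point of $R_i$ and $q$ is the $l$th point of $R_{i+1}$, then $p-q^*$ and $q-p^*$ both have direction $\theta_{T_i+d_i-j+l}$.*
2. *There are $\rho_i>0$ with $p^*=-\rho_ip$ for $p\in R_i$, and $\rho_i\rho_{i+1}=1$.*
3. *If $d_i,d_{i+1}\ge2$, then $R_i$ and $R_{i+1}$ are geometric progressions with the same ratio.*

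*Proof.* Both directions lie strictly between the two spokes. They increase strictly with $l$ and decrease strictly with $j$. A monotone lattice path from $(d_i,1)$ to $(1,d_{i+1})$ through $(j,l)$ gives $d_i+d_{i+1}-1$ increasing directions. By (1) these are all the available directions, which proves part 1.

The relation $p-q^*\parallel q-p^*$, valid for all $p$ and $q$, gives part 2. Comparing $(j,l)$ with $(j+1,l+1)$ gives part 3. ∎

If one $\rho_i$ equals $1$, then $P=-P$. If $t=2$, then $\rho_0=\rho_2=1/\rho_0$, so $P$ is a bipencil or an exponential cross. **From now on $t\ge3$.**

*Proof of Theorem B.* Halving lines pass through $O$, so blocks that do not contain $O$ have two points. Let $u$ and $w$ be the innermost points of $R_{i-1}$ and $R_{i+1}$, and put $\rho=\rho_{i-1}=\rho_{i+1}$.

At time $T_i+1$ the point $w$ is exchanged with the outermost point of $R_{i+t}$. So $w$ has level $d_i+1$ just after $T_i$. Similarly, $u^*$ has level $d_i+1$ just before $T_i$. Both therefore have the least positive height at time $T_i$, so $w+\rho u$ is parallel to $R_i$. The same argument at time $T_i+N$ shows that $\rho w+u$ is parallel to $R_i$. Since $u$ and $w$ are independent, $\rho=1$. ∎

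## 3. Runs

We say that $P$ has a *run of length $L$* if $P=-P$ and there are $L\le t$ consecutive one-point spokes $u_j$ satisfying $u_{j-1}+u_{j+1}=cu_j$ for a constant $c$.

**Lemma 4.** *If $L\ge4$ consecutive one-point spokes lie on a line, they form a run with $c=2$. If $P=-P$, the condition $L\ge4$ is unnecessary.*

*Proof.* Let $u,v,w$ be three consecutive ones, with $u^*=-\rho u$ and $w^*=-\rho w$, and let $v$ have direction $\theta_T$. The points $u^*,w^*,O$ lie on the same side of the line. So the direction of $w-u^*$ comes after that of $v-u^*$, which is $\theta_{T-1}$. Likewise the direction of $u-w^*$ comes before $\theta_{T+1}$. Hence
$$0\le\det(u+\rho w,\ w+\rho u)=(1-\rho^2)\det(u,w),$$
and $\rho\le1$. An adjacent triple gives $1/\rho\le1$. Once $\rho=1$, the same comparison gives $u+w\parallel v$, so $u+w=2v$. ∎

**Lemma 5.** *Suppose $P=-P$, and the points of $P$ with $x>0$ form an arithmetic progression of at least two points on the line $x=1$. Then $P$ is tricolumnar.*

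*Proof.* Normalise the progression to $(1,k-r/2)$, $0\le k\le r$. Let $A=\{a>0:(0,a)\in P\}$, which we may assume nonempty. By Lemma 3, the finite slopes greater than $r/2-1$ are $r/2-\frac12$, $r/2$, and $r/2+a$ for $a\in A$. The line from $(0,-a)$ to $(1,r/2-1)$ has slope $r/2-1+a$. So each $a\in A$ satisfies $a\in\{\frac12,1\}$ or $a-1\in A$. ∎

**Proposition 6.** *If $P$ has a run of length $13$, it is a centred polygon or a tricolumnar array.*

*Proof.* We have $c>0$. According as $c=2\cos\omega$ with $0<\omega<\pi/2$, $c=2$, or $c=2\cosh\omega$ with $\omega>0$, put
$$S(s)=\frac{\sin\omega s}{\omega},\qquad S(s)=s,\qquad\text{or}\qquad S(s)=\frac{\sinh\omega s}{\omega}.$$
Then $S''=\kappa S$ and $S'^2-\kappa S^2=1$ for a constant $\kappa$.

Interpolate the run by the solution of $u''=\kappa u$ with $u(j)=u_j$. After scaling, $\det(u(a),u(b))=S(b-a)$. The run spans an angle less than $\pi$, so $12\omega<\pi$ in the first case. Thus $S'>0$ on $[0,6]$ in every case. When $c=2$, let $x$ be the linear functional equal to $1$ on the run.

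Let $u_{-6},\dots,u_0$ be the last seven points of the run, and let $w$ be the innermost point of the next spoke.

**Claim.** *Either the next spoke is $\{u(1)\}$, or $c=2$ and $x(w)\le0$.*

By Lemma 3,
$$\text{for }s\in[-6,0],\quad u(s)\text{ is a direction of }P\text{ only if }2s\in\mathbb Z.\tag{2}$$
Put $H(s)=\det(u(s),w)$, which is positive on $[-6,0]$. At the first direction after $u_0$, the points $-u_0$ and $w$ share a block. Comparing heights in the direction $u_0$ gives, for $j=1,2$,
$$H(0)>S(j)\ \Longrightarrow\ -u_{-j}\text{ lies in this block}.\tag{3}$$
If $H(0)>S(2)$, then $-u_0,-u_{-1},-u_{-2},w$ are collinear, so $c=2$ and $x(w)=-1$. We may therefore assume $H(0)\le S(2)$.

Let $s_0$ be the largest $s\in[-6,0]$ with $H(s)=S(s+6)$; it exists and is negative. On $[s_0,0]$ write $H=S(\eta)$ with $0<\eta(s)\le s+6$, and put
$$a(s)=s-\eta(s),\qquad b(s)=s+\eta(s).$$
Then $a(s_0)=-6$, $a(0)\ge-2$ and $b(0)\le2$. By construction, both $w+u(a(s))$ and $w-u(b(s))$ are parallel to $u(s)$. Since $a+b=2s$, (2) gives
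$$a\in\mathbb Z\Rightarrow b\in\mathbb Z,\qquad\qquad b\in\mathbb Z,\ b\le0\Rightarrow a\in\mathbb Z.\tag{4}$$

The quantity $H'^2-\kappa H^2-1=S'(\eta)^2(\eta'^2-1)$ is constant, so $\eta'^2-1$ has constant sign. As $a(s_0)<a(0)$, it follows that $\eta'<1$ throughout. So $a$ is increasing. Define $s_j$ by $a(s_j)=-j$ for $2\le j\le6$. There are three cases.

*Case $\eta'<-1$.* Then $0<s_2-s_3<\frac12$, contrary to (2).

*Case $|\eta'|<1$.* Now $b$ is increasing and each $b(s_j)$ is an integer, so $b(s_4)\le0$. By (4), $b(s_6),b(s_5),b(s_4)$ are consecutive integers. Hence $\eta$, and so $H$, takes the same value at these three points. Thus $H'$ is a solution of $f''=\kappa f$ with two zeros in $[-6,0]$, and it vanishes identically. This gives $c=2$ and $x(w)=0$.

*Case $\eta'=-1$.* Then $b$ is a constant in $\{1,2\}$ and $w=u(b)$. If $b=2$, then (3) makes $u(2)+u(0)$ parallel to $u(2)+u(-1)$. This is false, since their directions are $u(1)$ and $u(\frac12)$. So $w=u(1)$.

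In this last case, suppose the spoke has a second point $\mu w$. With $U_j=S(j)/S(1)$, we have
$$\mu w+u_{-j}\ \parallel\ u_0+\nu_jw,\qquad \nu_j=\frac{\mu-U_j}{U_{j+1}}<\mu\qquad(j=1,2).$$
By Lemma 3, a positive $\nu_j$ must equal $1$. Taking $j=1$ gives $\mu=1+U_2$. But then $\nu_2=1/U_3\in(0,1)$, a contradiction. The claim is proved.

Apply the claim repeatedly at both ends of the run. If $c\ne2$, every spoke is a single point $u(j)$. From $u(t)=-u(0)$ we get $c=2\cos(\pi/t)$, and $P$ is a centred polygon. If $c=2$, the extension stops at both ends. The run then contains every point of $P$ with $x>0$, and Lemma 5 applies. ∎

## 4. Lines with many points

For a finite set $A\subset\mathbb R$ and an increasing affine map $\psi$, put $\delta_A(\psi)=|A\setminus\psi A|$. This quantity is subadditive under composition and unchanged by inversion. If $\psi\ne\mathrm{id}$, then apart from a possible fixed point, $A$ is a union of $\delta_A(\psi)$ segments of $\psi$-orbits.

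**Lemma 7.** *If $\delta_A(\psi),\delta_A(\psi')\le26$ and $|A|$ exceeds an absolute constant, then $\psi$ and $\psi'$ commute.*

*Proof.* Otherwise their commutator is a nontrivial translation with $\delta_A\le104$, so $A$ is a union of at most 104 arithmetic progressions. Also, one of the two maps is not a translation. So $A$ is covered by its fixed point and 26 geometric progressions centred there. Every progression has at most $|A|$ terms, and (J) gives $|A|=O(|A|^{2/3})$. ∎

**Proposition 8.** *In an exceptional set, every spoke has $O(1)$ points.*

*Proof.* Let $R_0$ be a longest spoke, and suppose that $d=d_0$ is large.

*Step 1: $d_1=1$.* Otherwise $R_0,R_1,R_2$ are geometric progressions with a common ratio $\lambda$, where $R_2$ may be a single point. Choose coordinates in which they point along $(1,0)$, $(1,1)$ and $(0,1)$.

Fix $q\in R_2$. The vectors $q-p^*$, $p\in R_0$, have slopes $\sigma=\alpha\lambda^i$ for $d$ consecutive values of $i$. By Lemma 3, each of these slopes satisfies
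$$\sigma=1,\qquad 1/\sigma=1+\beta\lambda^j,\qquad\text{or}\qquad\sigma=1+\gamma\lambda^j.$$
Here $\alpha,\beta,\gamma$ are positive constants, and $j$ ranges over fewer than $2d$ consecutive integers. By (J), $d=O(d^{2/3})$, a contradiction.

*Step 2: the next points are collinear.* Now choose coordinates with $R_0$ pointing down, and write $R_t=\{0\}\times A$. List the points with $x>0$ as $q_k=(x_k,y_k)$, $k\geq 1$, spoke by spoke and outward along each spoke. Put $\varphi_k(a)=(a-y_k)/x_k$, the negative of the slope from $(0,a)$ to $q_k$.

Suppose $q_k$ is the $j$th point of $R_i$. By (1), there are $d+2(k-j)+d_i-1$ directions strictly between $R_0$ and $R_i$. The $d$ directions from $R_t$ to $q_k$ are among them. They are followed by $d_i-j$ others, which join the innermost point of $R_t$ to the points of $R_i$ beyond $q_k$. So they are among the first $d+2k-2$ directions after $R_0$.

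For $2\le k\le14$, the map $\psi_k=\varphi_1^{-1}\varphi_k\ne\mathrm{id}$ therefore has $\delta_A(\psi_k)\le26$. By Lemma 7 these maps commute, so they are all translations or have a common fixed point. In either case the points $q_k$ with $k\le14$ are collinear. Their line misses $O$, because $q_1\in R_1$ and $q_2\in R_2$.

If $q_{14}$ exists, then $q_1,\dots,q_{13}$ are one-point spokes. Lemma 4 and Proposition 6 show that $P$ is not exceptional.

*Step 3: at most 13 points have $x>0$.* Then there are at most $d+26$ directions between $R_1$ and $R_t$. Write $R_0=\{0\}\times(-\rho A)$. The directions from $R_0$ to $q_1$ and $q_2$ give $\delta_{-\rho A}(\psi_2)\le26$. By Lemma 7, $\psi_2$ commutes with its conjugate under $a\mapsto-\rho a$.

A fixed point $a_0$ of $\psi_2$ would be nonzero, as the line $q_1q_2$ misses $O$. The conjugate would then have the different fixed point $-a_0/\rho$, which is impossible. So $\psi_2$ is a translation, and the points with $x>0$ lie on a vertical line.

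Starting from $R_t$ instead gives the same conclusion for $x<0$. Hence $\rho_1=\rho_2=1$. By Lemmas 4 and 5, $P$ is tricolumnar. ∎

**Proposition 9.** *Let $P$ be exceptional and let $\ell$ be a line missing $O$. Suppose $h$ points of $P$ lie strictly between $\ell$ and its parallel through $O$. Then $|P\cap\ell|=O(h+1)$.*

*Proof.* We may assume that $k=|P\cap\ell|$ is large, and that $\ell$ has direction $\theta_0$ and positive height. Let $X$ be the union of the spokes with $1\le T_i\le k/2$. Its points have positive height at time $0$. By (1) and Proposition 8, $|X|=k/4+O(1)$.

Suppose $z\in X$ is higher than $\ell$ at time $0$. It reaches height zero by time $k/2$, while the points of $(P\cap\ell)\setminus X$ still have positive height. So by then $z$ has shared a block with each of them. These blocks occur at distinct times, since $z\notin\ell$. Thus $k-|X|\le k/2$, which is false.

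Hence, among the $\Omega(k)$ consecutive spokes forming $X$, all but at most $h$ are single points on $\ell$. By Lemma 4 and Proposition 6, no 13 of these are consecutive. The bound follows. ∎

In particular, in an exceptional set and for $H\ge1$,
$$\text{a block containing a level in }[-H,H]\text{ has }O(H)\text{ points}.\tag{5}$$

## 5. The tiling

From now on $P$ is exceptional. For subsets of $P$ we define blocks and diamonds as before, always using the times of $P$.

**Proposition 10.** *For each $H\ge1$ there are $O_H(1)$ time intervals, each shorter than $N/2$, that cover all but $O_H(1)$ of $[0,2N]$ and have the following property. For each interval $I$ we can delete some points whose levels are constant on $I$, including $O$, to obtain a set $P_I$. Number the levels of $P_I$ by half-integers, with barrier $0$ in the place of $O$. Then:*

**(a)** *The strip $I\times[-H,H]$ is tiled by diamonds of blocks of $P_I$. These blocks have even size, and their corners lie in one lattice $\{(\tau,y)\in\mathbb Z^2:\tau+y\equiv\varepsilon \pmod 2\}$.*

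**(b)** *Each point visiting the strip either moves up in all its blocks there (a "riser") or moves down in all of them (a "faller").*

**(c)** *For $1\le K\le H$, the blocks meeting $I\times[-K,K]$ have size $O(K)$.*

*Proof.* Using (5), choose $H_1$ so that every block meeting the levels $[-2H-5,2H+5]$ lies within $[-H_1,H_1]$. Remove the times at which some barrier in $[-H_1-1,H_1+1]$ is uncovered. By Lemma 2, these form $O_H(1)$ unit intervals. Cut the remainder into intervals shorter than $N/2$, and trim $O_H(1)$ from their ends.

On such an interval, the traces on each barrier abut and have even length. So their endpoints have a fixed parity. Call a level $y$ *still* if the barriers $y\pm\frac12$ have the same parity.

Suppose a block contains $y$, but not as an end level. Its traces on $y\pm\frac12$ coincide if it is centred at $y$, and otherwise their half-lengths differ by one. So it is centred at $y$ exactly when $y$ is still.

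Suppose instead that $y$ is an end level, say the lowest, of a block at time $T$. Its trace on $y+\frac12$ is $[T-1,T+1]$. Assume that $T$ is interior to a trace $[T'-d,T'+d]$ on $y-\frac12$. That trace belongs to another block containing level $y$, so $T'\ne T$ and $d\ge2$. The trace of this other block on $y+\frac12$ contains $[T'-d+1,T'+d-1]$, and so overlaps $[T-1,T+1]$. This contradicts Lemma 1. Thus $T$ is an endpoint on $y-\frac12$, and $y$ is not still.

Consequently the points at still levels never move. Every odd block has one at its centre, and blocks contain no other still levels. Level $0$ is still. No two adjacent levels are still, since the barrier between them is covered.

Delete the still points. The two barriers beside a still level have identical traces and merge into one barrier with the same traces. Now all blocks are even and adjacent barriers have opposite parities. Hence all corners lie in one lattice as in (a).

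The diamonds of width 2 with corners in this lattice tile the plane; call them *cells*. The diamond of a block is the union of the cells whose horizontal diagonals lie in its traces. Since the traces tile the barriers, (a) follows. A new level $y$ comes from an old level of absolute value at most $2|y|+1$, so (5) gives (c).

Picture each point as travelling horizontally and jumping at the times of its blocks. A point that enters a diamond through the lower left side moves up and leaves through the upper right side. It then enters the next diamond through the lower left side. So it keeps rising while it is in the strip, and, followed forward or backward, it crosses barrier $0$ upward within time $O_H(1)$. The analogous statement holds for falling points. The upward and downward crossings of one point are at least $N$ apart. After a further trimming, this proves (b). ∎

After shifting the origin, let *cell $(a,b)$* be the cell centred at time $a+b-1$ and level $b-a$. It lies in *row* $a$ and *column* $b$. A block of $2m$ points is an $m\times m$ *square* of cells, containing $m$ risers and $m$ fallers. We call it a *unit* square if $m=1$, and *big* otherwise.

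Risers travel along rows and fallers along columns. A square reverses the order of its $m$ risers, and also that of its $m$ fallers. The line through the two points of a unit square contains no other point of $P_I$.

We shall choose a large absolute constant $K$, and take $H$ to be a sufficiently large multiple of $K$. By (c), all the constructions below then stay inside the tiled strip. We keep $O_K(1)$ away from the ends of $I$, trimming $I$ when necessary.

**Lemma 11.** *Suppose $J$ risers in consecutive rows leave their squares at the same boundary between two columns, and no later square contains two of them. Then the $j$th next passes through at least $2\min(j-1,J-j)$ unit squares. The same holds for fallers, and with time reversed.*

*Proof.* Let $x_j$ be the number of unit squares that the $j$th riser traverses before its first big square. If $1<j<J$, this square covers an adjacent row but does not contain the riser that started there. That riser must already have left its row through an earlier big square. So $x_j\ge2+\min(x_{j-1},x_{j+1})$. Iterating gives the bound. ∎

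**Lemma 12.** *Every square meeting the band $|y|\le4K$ has side at most $13$.*

*Proof.* Suppose that $Q=\{1\le a\le m,\ 1-m\le b\le0\}$ is a square with $m\ge14$. Its time is $0$. Take its line $\ell$ to be vertical, and let $\sigma_T$ be the slope of $\theta_T$. This is strictly monotone for $0<T<N$.

Let $p_i$ be the riser leaving $Q$ in row $i$. The points $p_1,\dots,p_m$ lie in this order on $\ell$. By Lemma 11, the cells $(i,j)$ with $1\le j\le2\min(i-1,m-i)$ are unit squares. Let $c_j$ be the faller through these cells in column $j$. Let $\varphi_j:\ell\to\mathbb R$ be the affine bijection sending $z$ to the slope of $zc_j$. For these cells,
$$\varphi_j(p_i)=\sigma_{i+j-1}.$$

Put $i_0=\lfloor m/2\rfloor$. Rows $i_0,i_0+1,i_0+2$ contain such cells for all $j\le m-4$. So for $j\le m-5$, the affine map $\varphi_{j+1}\varphi_j^{-1}$ sends $\sigma_T$ to $\sigma_{T+1}$ whenever $|T-i_0-j|\le1$. Successive maps agree at two points, so they all equal one map $\psi$. Using also columns 1 and 2, and $i_0\geq 7$, we obtain
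$$\psi(\sigma_T)=\sigma_{T+1}\qquad(2\le T\le m+3).\tag{6}$$

The points $c_1,\dots,c_6$ are collinear. Indeed, if $\psi$ is a translation, they lie on a vertical line. If $\psi$ fixes $\sigma$, they lie on the line of slope $\sigma$ through $\varphi_1^{-1}(\sigma)$. So at most one square contains two of them, and it then contains all six.

These six fallers traverse unit squares in rows $4,\dots,m-3$. Lemma 11 therefore applies to them either backward from row $4$ or forward from row $m-3$. Thus $c_3$ and $c_4$ pass through unit squares $(i,3)$ and $(i,4)$, either for all $0\le i\le3$ or for all $m-2\le i\le m+1$.

The riser $z_i$ through these two cells is joined to $c_3$ with slope $\sigma_{i+2}$, and to $c_4$ with slope $\sigma_{i+3}$. By (6), the two lines meet at $\varphi_3^{-1}(\sigma_{i+2})\in\ell$. So $z_i$ is this point, and it is one of $p_1,\dots,p_m$. By monotonicity, we have found four of the $p_i$ before $p_4$, or four after $p_{m-3}$. In either case there are only three. ∎

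Hence, in this band, a point moves at most 25 levels in one block, and its consecutive blocks are at most 25 time units apart. We call these facts the *speed bounds*.

The next proof uses the converse of Pascal's theorem, as in [P].

**Lemma 13.** *For every big square centred in $|y|\le2K$, there is a big square with a strictly higher centre. The two centres differ by at most $30$ in time and in level.*

*Proof.* Place the square $Q$ as in Lemma 12, now with $2\le m\le13$, and let $\ell$ be its line. Consider the cells outside $Q$ with $-1\le a\le2$ and $0\le b\le3$.

Suppose one of them lies in a big square $\{\alpha<a\le\alpha+m',\ \beta<b\le\beta+m'\}$. Then $\alpha<m$ and $\beta+m'\ge0$. Disjointness from $Q$ forces $\beta\ge0$ or $\alpha+m'\le0$. In both cases its centre has level $\beta-\alpha>-m$, so it is higher than the centre of $Q$, as required.

Otherwise all these cells are unit squares. Let $p_a$ and $c_b$ be their risers and fallers. The line $p_ac_b$ has direction $\theta_{a+b-1}$ unless $(a,b)=(2,0)$, and $p_1,p_2,c_0\in\ell$.

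For $(a,b)=(-1,0),(-1,1),(0,1)$, consider the two triples of lines
$$p_ac_{b+1},\ \ p_{a+1}c_{b+2},\ \ p_{a+2}c_b\qquad\text{and}\qquad p_{a+1}c_b,\ \ p_{a+2}c_{b+1},\ \ p_ac_{b+2}.$$
They define distinct cubic polynomials which, after scaling, have the same leading form. Their difference is a nonzero polynomial of degree at most 2 vanishing at the six points involved.

Successive sextuples share five points. No four of these five are collinear, since any four include the two points of a unit square. So the three polynomials are proportional. The resulting conic contains $p_1,p_2,c_0$, and hence contains $\ell$. The points $p_0,c_1,c_2$ lie on the conic but not on $\ell$, so they are collinear. This contradicts the fact that $(0,1)$ is a unit square. ∎

**Lemma 14.** *Every time window of length $30$ in $I$ contains the centre of a cell that has level in $[-3,3]$ and belongs to a big square. If $K$ is large and $I$ is long enough in terms of $K$, then some $\Omega(\log K)$ big squares occur at the same time and have centres at levels in $[0,K]$.*

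*Proof.* Suppose the first statement fails. We may assume that the cells $(j,j)$ are centred on barrier $0$, and that all cells with $1\le a,b\le13$ and $|a-b|\le3$ are unit squares. The fallers $u_j$ in the cells $(j,j)$ are consecutive one-point spokes, and the risers are the $u_j^*$. For $|a-b|\le3$, the direction of $u_b-u_a^*$ depends only on $a+b$.

The cases $|a-b|=2$ give $\rho_i=1$ and $u_{j-1}+u_{j+1}=\gamma_ju_j$ for some scalars $\gamma_j$. The cases $|a-b|=3$ give
$$u_{j-1}+u_{j+2}=(\gamma_j-1)u_j+(\gamma_{j+1}-1)u_{j+1}\ \parallel\ u_j+u_{j+1}.$$
So $\gamma_j$ is constant. This is a run of length 13, contrary to Proposition 6.

Now start near any time $\tau$ with a big square near level $0$, and apply Lemma 13 repeatedly. For each $1\le j\le K/30-1$, we find a big square centred at a level in $[30j,30j+30)$ and at a time within $O(j)$ of $\tau$. So there are $\Omega(|I|/j)$ big squares in this range of levels. Sum over $j$ and average over the integer times in $I$. ∎

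## 6. Periodicity

We first show that a sufficiently long string of consecutive points determines its neighbours.

**Lemma 15.** *The following holds for every sufficiently large absolute constant $R$. Let $A$ and $A'$ be point sets, with blocks defined by the same sequence $\theta_T$ and levels numbered consecutively by half-integers. Let $J$ consist of $R$ consecutive levels, and let $\tau\notin\mathbb Z$. Suppose that within distance $R$ of $\{\tau\}\times J$, both sets satisfy (a) and (b), with squares of side at most $13$.*

*If at time $\tau$ each level of $J$ holds the same point in $A$ as in $A'$, then the same is true of the level just above $J$ and the level just below $J$.*

*Proof.* By symmetry it suffices to treat the level above. Call a square *common* if it occurs for both sets, with the same diamond and the same line.

At either integer time adjacent to $\tau$, a block that lies in $J$ and avoids its end levels is common. So passing an integer time loses at most 26 levels of agreement at each end. Let $J^\circ$ be $J$ with $C$ levels removed from each end, for a suitable absolute constant $C$. By the speed bounds, a point in $J^\circ$ at time $\tau$ has the same last square before $\tau$ in both sets, and the same position in it. In particular, it rises in both sets or falls in both.

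Let $Y$ be the top level of $J^\circ$, and put
$$B=[\tau+30,\ \tau+C_1]\times[Y-C_1,\ Y-30].$$
By the speed bounds, we can choose the absolute constant $C_1$ so that any faller starting just above $J$ at time $\tau$ passes through two consecutive squares contained in $B$. Take $R$ large compared with $C_1$.

*Every square of either set contained in $B$ is common.* Let $p$ be a riser of such a square. At time $\tau$ it lies in $J^\circ$. We show by induction that its squares are common, from the last one before $\tau$ up to the given one.

Suppose $p$ leaves a common diamond at time $\tau_1$, and let $Q,Q'$ be its next squares in $A,A'$. Both lie below level $Y$. Tracing their risers backward shows that all of them were in $J^\circ$ at time $\tau$. So these points belong to both sets and rise in both.

A riser that has $f$ risers below it just before a block at time $T$ enters that diamond at time $T-f-\frac12$. So $Q$ and $Q'$ have times $\tau_1+f+\frac12$ and $\tau_1+f'+\frac12$, where $f,f'$ are the corresponding counts for $p$. Say $f\ge f'$.

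If $f=0$, the two times agree. If $f>0$, then $p$ and those $f$ risers also lie in a block of $A'$ at the time of $Q$. The point $p$ enters the diamond of this block no later than $\tau_1$, so this block is $Q'$. In both cases $Q$ and $Q'$ have the same time. They therefore have the same line and the same risers. Since $p$ enters both at the same level, they have the same diamond. This completes the induction.

Now let $z\in A$ and $z'\in A'$ be the points just above $J$, and suppose $z\ne z'$. After moving $\tau$ slightly and exchanging the sets if necessary, we may assume that $z$ is strictly lower than $z'$. Then $z\notin A'$. The hypotheses are symmetric under reversal of time, so we may also assume that $z$ is a faller.

The point $z$ passes through two consecutive squares in $B$, and both are common. The faller of $A'$ that passes between them through the same edge lies on both of their lines. These lines are not parallel, so this faller is $z$, a contradiction. ∎

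**Proposition 16.** *For a suitable absolute constant $K$, the following holds whenever $I$ is longer than an absolute constant. There are an integer $1\le h\le K$ and a map $g(p)=\lambda p+v$ with $\lambda>0$ such that, throughout $I$, if $p$ has level $y\in[-2K,2K]$, then $g(p)$ is the point of $P_I$ at level $y+h$.*

*Proof.* Fix a large even $R$ as in Lemma 15, and a sufficiently large multiple $R'$ of $R$. By Lemma 12, the tiling within distance $R'$ of the centre of a big square has only boundedly many possible patterns, up to translation.

Choose $K>R'$ so large that Lemma 14 gives two big squares with the same pattern at the same time $T$. Let their centres have levels $y_1$ and $y_1+h$ in $[0,K]$, with $h>0$. Let $J$ be the $R$ levels nearest $y_1$. For a point $p$ in $J$ at time $T+\frac14$, let $p'$ be the point $h$ levels higher.

A vertical section of a diamond contains equally many risers and fallers. So $J$ contains more than 26 of each. By the speed bounds, every riser in $J$ shares a block with every faller in $J$ within distance $O(R)$. This happens in the future if the riser is lower, and in the past otherwise. The pattern determines the time of that block. Hence $pr\parallel p'r'$ for every riser $p$ and every faller $r$ in $J$.

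Take two risers $p,q$ of the first big square. Then $p'-q'$ is a positive multiple of $p-q$. So there is a map $g$ of the stated form with $g(p)=p'$ and $g(q)=q'$.

A faller $r$ in $J$ off the line $pq$ is determined by its directions to $p$ and $q$, so $g(r)=r'$. There are more than 13 such fallers. Every riser in $J$ therefore meets them in at least two directions, and is also mapped correctly. The same argument then handles the remaining fallers.

Thus $P_I$ and $g^{-1}(P_I)$ agree on $J$, once the levels of the second set are lowered by $h$. Repeated use of Lemma 15 extends this agreement to $[-2K,2K]$. Passing an integer time, forward or backward, loses at most 26 levels at each end, and Lemma 15 restores them. So the agreement holds throughout $I$. ∎

The constants $K$ and $H$ are now fixed.

**Proposition 17.** *An exceptional set is a union of $O(1)$ arithmetic progressions, where single points are allowed.*

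*Proof.* For each interval $I$, let $X_I$ be the set of points that cross barrier $0$ during $I$. By (1) and Proposition 8, $|X_I|=O(|I|+1)$, and the $O(1)$ sets $X_I$ cover all but $O(1)$ points of $P$. So it suffices to treat $X_I$ when $I$ is longer than an absolute constant.

Let $g$ be given by Proposition 16. When $p\in X_I$ crosses barrier $0$, the point $g(p)$ is $h$ levels higher. Hence $g(p)\neq p$, and $g(p)$ crosses barrier $0$ within time $O(1)$. So $g(p)\in X_I$ for all but $O(1)$ points $p\in X_I$. Therefore $X_I$ is a union of $O(1)$ orbit segments $\{p,g(p),\dots,g^k(p)\}$. If $g$ is a translation, we are done.

Suppose instead that $\lambda\ne1$, and use the fixed point of $g$ as the origin for the rest of this proof. By Lemma 14, there are big squares near level $0$ at $\Omega(|I|)$ distinct times, with all their points in $X_I$. The line of such a square misses the origin. Otherwise $g$ would preserve the line, and would send the top point of the block to a higher point of the same block.

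Choose three points from each of these squares. By pigeonhole, $\Omega(|I|)$ of the triples have the form $\lambda^ia,\ \lambda^jb,\ \lambda^ke$, with fixed vectors $a,b,e$ and exponents of size $O(|I|)$. The three vectors are pairwise independent, so $e=\alpha a+\beta b$ with $\alpha\beta\ne0$. Collinearity of the triple means
$$\alpha\lambda^{k-i}+\beta\lambda^{k-j}=1.$$
The pair $(k-i,k-j)$ determines the direction of the line, so distinct times give distinct solutions. By (J), $|I|=O(|I|^{2/3})$, which is false when $I$ is long. ∎

## 7. Proof of Theorem A

Suppose there are exceptional sets with $n\to\infty$. By Proposition 17, each is a union of a bounded number of arithmetic progressions. Pass to a subsequence along which this number is constant and the size of each progression, divided by $n$, converges. Call a progression *long* if its limit is positive. There is at least one long progression. For some fixed $\epsilon>0$, each long progression eventually has at least $\epsilon n$ points. The other progressions contain $o(n)$ points in total.

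*The long progressions are parallel when $n$ is large.* Suppose two are not, and use their lines as coordinate axes. They become $X\times\{0\}$ and $\{0\}\times Y$, where $X$ and $Y$ are progressions of difference 1.

Fix an integer $r>2/\epsilon$, and choose $r$ consecutive elements $x\in X$ with $|x|\ge\epsilon n/3$. Each set $-Y/x$ consists of slopes of $P$. Suppose that the sets for two distinct chosen values $x,x'$ share two elements. The difference of these elements is $i/x=j/x'$ for distinct integers $i,j$. Hence
$$1\le|i-j|=\frac{|i|\,|x-x'|}{|x|}\le\frac{3r|i|}{\epsilon n}.$$
Since $|Y|\le n$, the two sets share at most $3r/\epsilon+1$ elements. So $P$ has at least $r\epsilon n-O_{r,\epsilon}(1)>n$ directions, a contradiction.

By Proposition 8, the lines of the long progressions miss $O$. Let $\ell$ be the one nearest to $O$. The open strip between $\ell$ and its parallel through $O$ meets no long progression, so it contains $o(n)$ points of $P$. Proposition 9 now gives $|P\cap\ell|=o(n)$, whereas $|P\cap\ell|\ge\epsilon n$. This contradiction proves Theorem A. ∎
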